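# Systematic codes correcting k deletions with k+1 redundant symbols over alphabets of size $n^{2k-1+o(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k\ge2$ we construct systematic codes that correct $k$ deletions with the optimal number $k+1$ of redundant symbols, over an alphabet of size $n^{2k-1+o(1)}$. Encoding and decoding are deterministic and take polynomial time. For two deletions this lowers the alphabet exponent from $7$ to $3$, which is below the exponent $4$ previously known by an existence argument. Over any fixed alphabet, the method gives polynomial-time systematic codes correcting $k$ edits with $(2k-1+o(1))\log n$ redundant bits. That leading term was previously known only for nonconstructive, nonsystematic codes.

## 1. Introduction

A code is *systematic* if it maps each message $x$ of length $n$ to $x$ followed by redundant symbols. All symbols are subject to errors. Logarithms are binary, $k$ is fixed, and $n$ is sufficiently large.

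### Previous results

**Large alphabets.** By a bound of Liu and Xing [8], correcting $k$ deletions requires at least $k+1$ redundant symbols. Grishin and Zabokritskiy [6] studied the alphabet size $q$ at which a systematic code can attain this number. They proved that:

- for $k=2$, some $q<2^{32}n^7$ allows polynomial-time encoding and decoding;
- for every $k$, such codes exist with $q=O(n^{2k})$, by a nonconstructive argument;
- $q=\Omega(n^k)$ is necessary.

They left open efficient codes with $q=O(n^4)$ for $k=2$, and efficient codes over any polynomial-size alphabet for $k>2$.

**Fixed alphabets.** En Gad [4] proved that codes correcting $k$ edits (insertions, deletions and substitutions) exist with $(2k-1)\log n+O(\log\log n)$ redundant bits. His codes are neither explicit nor systematic.

The best explicit codes have leading term $2k\log n$. They are due to Guruswami and Håstad [7] for two deletions. For general $k$ they are due to Bui, Wang, Hagiwara and Vu [2], Gabrys, Singhvi and Yaakobi [5], and Xie and Chen [14]. The systematic constructions [11, 12] have leading coefficients $4k$ and $4k-1$. Both [2] and [14] ask for an explicit construction with coefficient $2k-1$, and [14] asks for it "ideally in systematic form".

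### New results

Throughout, put $c=\lceil\log\log\log n\rceil$ and $\varepsilon=1/c$. All algorithms are deterministic and compute their auxiliary data from $n$.

**Theorem 1.** Fix $k\ge2$. For all large $n$ there are a power of two $q=n^{2k-1+O(\varepsilon)}$ and a systematic $q$-ary code with $n$ information symbols and $k+1$ redundant symbols that corrects up to $k$ deletions. Encoding and decoding take time polynomial in $n$.

In particular, three redundant symbols suffice for two deletions with $q=n^{3+o(1)}$. This settles both problems from [6] mentioned above, and improves the existence bound by a factor $n^{1-o(1)}$ for every $k\ge 2$.

**Theorem 2.** Fix $k\ge1$ and $q\ge2$. For all large $n$ there is a systematic $q$-ary code with $n$ information symbols and $(2k-1+O(\varepsilon))\log_q n$ redundant symbols that corrects any $k$ edits. Encoding and decoding take polynomial time.

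This gives the leading coefficient asked for in [2, 14]. Both results are asymptotic, and our lower-order term is larger than En Gad's.

The theorems follow from a sketch that works for *every* word. A *$b$-edit at position $t$* changes a word $PwS$ with $|P|=t$ into $Pw'S$, subject to three conditions: $|w|,|w'|\le b$; the two lengths differ by at most one; and $w,w'$ have different multisets of letters. The inverse of a $b$-edit is a $b$-edit. Ordinary edits are $1$-edits.

**Theorem 3.** Fix $k,b\ge1$, and let $|\Sigma|=\lfloor2^{\sqrt{\log n}}\rfloor$. There are polynomial-time computable maps $H_0,\dots,H_k:\Sigma^n\to\{0,1\}^h$, with
$$h=\Big(\frac{2k-1}{k+1}+O(\varepsilon)\Big)\log n,$$
that have the following property. If $1\le a\le k$ and distinct $z,z'\in\Sigma^n$ are joined by at most $2a$ successive $b$-edits, then $H_i(z)=H_i(z')$ for at most $a$ indices $i$.

### Method and credit

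Suppose each symbol had a label that approximates its position and is unchanged by edits elsewhere. An edit would then change a histogram of labels only locally, and Varshamov's argument [13] would give the exponent $2k-1$.

We construct about $\sqrt{\log n}$ labelings such that any edit of any word disturbs only an $O(\varepsilon)$ fraction of them. Each labeling receives an equal share of the sketch, so little is lost on the disturbed ones. All labelings approximate the same true positions. A union bound therefore pays for the edit positions once, not once per labeling.

Several ingredients come from earlier work:

- Linear hashing of local statistics, with nearby edits counted separately, is used by En Gad [4].
- Our anchors are a locally consistent parsing in the style of [3, 9].
- Randomized decompositions that are stable under edits appear in Bhattacharya and Koucký [1]. Ours must use very few random bits and produce short pieces even in repetitive words.
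- Randomly shifted rounding is as in [10].
- The tag and index fields in Section 2 are from [6].

## 2. From the sketch to codes

### Proof of Theorem 1

Apply Theorem 3 with $b=2k+1$. Put
$$f_0=\lceil\log(k+1)\rceil,\qquad f=\max\{h+2f_0,\ \lceil\log((k+1)(n+k))\rceil\}.$$
Let $F=\mathbb F_{2^f}$. The alphabet is $F^{k+1}$, and we also read its elements as bit strings. Since $(2k-1)/(k+1)\ge1$, its size is $q=n^{2k-1+O(\varepsilon)}$.

**Colors.** The color of position $i$ in a word $x$ has one entry for each $d\in[-k,k]$. The entry is blank if position $i+d$ does not exist or $x_{i+d}=x_i$. Otherwise it records the first bit position at which $x_i$ and $x_{i+d}$ differ, and the value of that bit in $x_i$.

There are $(\log n)^{O(1)}$ colors, so the color word $\operatorname{col}(x)$ can be regarded as a word over $\Sigma$. A deletion in $x$ causes a $(2k+1)$-edit of $\operatorname{col}(x)$. Moreover,
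$$\operatorname{col}(x)=\operatorname{col}(x'),\quad x'_i=x_{i+d},\quad |d|\le k\quad\Longrightarrow\quad x'_i=x_i.\tag{1}$$
Indeed, if $x_{i+d}\ne x_i$, the common color specifies a bit on which $x'_i$ agrees with $x_i$ and disagrees with $x_{i+d}$.

**Encoder.** The *tag* of a symbol is its first $f_0$ bits. Let $\operatorname{tag}(x)$ be the least tag carried by none of the last $k$ symbols of $x$.

Take a Cauchy matrix over $F$ with $k(k+1)$ rows and $(k+1)n$ columns. All its square submatrices are nonsingular. Apply it to $x\in F^{(k+1)n}$ and split the result into $R_0(x),\dots,R_k(x)\in F^k$.

For $i=0,\dots,k$, append one symbol. Its first $F$-coordinate holds $\operatorname{tag}(x)$, the index $i$, and $H_i(\operatorname{col}(x))$. Its other coordinates are $R_i(x)$.

**Correctness.** It suffices to treat exactly $k$ deletions. Suppose the codewords of $x$ and $x'$ yield the same word after losing $a$ and $a'$ information symbols, respectively. Then $a+1$ and $a'+1$ redundant symbols survive. The last received symbol is redundant on both sides, so $\operatorname{tag}(x)=\operatorname{tag}(x')$.

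Suppose $a>a'$. The $(a'+2)$-th symbol from the end is redundant for $x$, so it carries this tag. It is also one of the last $a'+1\le k$ symbols of $x'$, a contradiction. By symmetry, $a=a'$. If $a=0$, then $x=x'$.

If $a\ge1$, the index fields show that the same $a+1$ redundant symbols survive on both sides. The color words are joined by $2a$ successive $b$-edits, so they are equal by Theorem 3.

The common subsequence of length $n-a$ matches positions at distance at most $a$. By (1), $x$ and $x'$ differ in at most $a$ symbols. Thus $x-x'$ has at most $a(k+1)\le(a+1)k$ nonzero $F$-coordinates. It is annihilated by $(a+1)k$ rows of the Cauchy matrix, so $x=x'$.

To decode, enumerate the $O((nq)^k)$ supersequences of length $n+k+1$ of the received word, and test each by re-encoding. ∎

### Proof of Theorem 2

Use Theorem 3 with $b=1$. Encode the sketch $(H_0(x),\dots,H_k(x))$ as a word $s(x)$ of a $q$-ary code of edit distance greater than $2k$, and append $s(x)$ to $x$. The sketch has length $O(\log n)$. The greedy construction therefore finds this code in polynomial time and adds only $O(\log\log n)$ symbols.

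Suppose $x\,s(x)$ and $x's(x')$ have an alignment of cost at most $2k$. It aligns $x$ with a prefix $y$ of $x's(x')$ at cost $e_1$, and the remaining parts at cost $e_2$. Then $\big||y|-n\big|\le\min(e_1,e_2)$. Hence both pairs $x,x'$ and $s(x),s(x')$ are at edit distance at most $e_1+e_2\le2k$. So the sketches are equal, and $x=x'$.

To decode, test all words within $k$ edits of the received word. ∎

The rest of the paper proves Theorem 3. From now on, "edit" means $b$-edit, and all words have length within $2k$ of $n$. A quantity is *small* if it is at most $(\log n)^{o(1)}$. Note that $\exp(c^{O(1)})$ is small.

## 3. Cutting a sequence of integers stably

Consider sequences $g=\alpha\beta\gamma$ and $g'=\alpha\beta'\gamma$ of at most $n$ integers each. Suppose $\beta$ and $\beta'$ each have between $1$ and $c$ entries, and their sums differ by at most $1$. We call $g$ and $g'$ *neighbors*.

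Cuttings of $g$ and $g'$ into consecutive pieces are *compatible* if they coincide, except that one piece $\alpha_0\beta\gamma_0$ is replaced by $\alpha_0\beta'\gamma_0$. Here $\alpha_0$ is a suffix of $\alpha$ and $\gamma_0$ is a prefix of $\gamma$. We call these two pieces *distinguished*.

**Lemma 4.** There are a small power of two $K\ge2$, a small integer $W$, and a small set $\mathcal S$ of seeds with the following property. Each seed defines a polynomial-time rule for cutting sequences with entries in $[K,2n]$. For any neighbors, all but an $\varepsilon$ fraction of the seeds give compatible cuttings whose distinguished pieces have at most $W$ entries.

*Proof.* Set
$$M_0=16c^2,\qquad C=2M_0^2+2c,\qquad M=44c^2C,$$
$$T_1=1,\qquad T_{j+1}=2MC(T_j+M),\qquad D=MCT_{C+1},\qquad \Theta=D^{C+1}.$$
Let $K$ be the least power of two with $K\ge\Theta$, and put $W=CT_{C+1}+c$. All these numbers are at most $\exp(c^{O(1)})$.

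The *class* of an integer $y$ is $\lfloor\log_{1+1/\Theta}y\rfloor$. Classes can be written with $\ell_0=O(\log\log n)$ bits.

We cut in stages $0,\dots,C$, using independent uniform random choices. Each stage marks some entries and cuts after them.

**Stage 0.** Let $p_0$ be the least prime with $p_0\ge M_0^5\ell_0$. Read the bits of a class $\chi$ as the coefficients of a polynomial $f_\chi$ over $\mathbb F_{p_0}$. Choose $r_0,r_1,r_2\in\mathbb F_{p_0}$. Mark all entries of class $\chi$ if the least nonnegative residue of $r_1f_\chi(r_0)+r_2$ is less than $p_0/M_0$.

Each class is marked with probability in $[1/M_0,2/M_0]$. Given $M_0^2$ distinct classes, their values $f_\chi(r_0)$ are distinct except with probability $1/M_0$. Conditional on such an $r_0$, their marking events are pairwise independent. By Chebyshev's inequality, the probability that none is marked is then at most $1/M_0$.

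Apply this to the first $M_0^2$ distinct classes of $\gamma$, and to those of $\alpha$ read backwards, whenever that many exist. Also exclude the event that an entry of $\beta$ or $\beta'$ is marked. The total failure probability is at most $(4c+4)/M_0\le\varepsilon/2$. Outside this event, the cuttings are compatible and each distinguished piece has at most $C$ classes.

**Stage $j$, for $1\le j\le C$.** Choose
$$T\in\{T_j,\dots,T_j+M-1\},\qquad \theta\in\{0,1/\Theta,\dots,1-1/\Theta\}.$$
Process each current piece separately. A class is *heavy* if it occurs at least $T$ times in the piece, and *light* otherwise. Leave the piece alone unless it has between $1$ and $C$ heavy classes.

For each heavy class $\chi$, let $v_\chi$ be the least positive integer of class $\chi$. Let $v$ be the largest $v_\chi$, and call its class the *top* class. Note that $v\ge K/2$.

By Dirichlet's simultaneous approximation theorem, there is an integer $1\le Q\le D^C$ such that every $v_\chi/(Mv)$ is within $1/(DQ)$ of a multiple of $1/Q$. Take the least such $Q$. Assign weights as follows:

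- an entry $y$ of heavy class $\chi$ has as its weight $\omega(y)$ that multiple of $1/Q$;
- a light entry has weight $\omega(y)=y/(Mv)$.

In the piece $y_1y_2\cdots$, mark $y_i$ if the fractional part of $\theta+\omega(y_1)+\dots+\omega(y_i)$ is less than $2/M$.

*Compatibility is preserved.* Suppose the earlier stages succeeded. The class counts of the two distinguished pieces differ by at most $2c$ in total. Their sets of heavy classes therefore differ with probability at most $2c/M$. Assume these sets agree and are nonempty. Then the weight functions agree, and so do the marks in $\alpha_0$.

Each entry of $\beta$ or $\beta'$ is marked with probability at most $3/M$. These events have total probability at most $6c/M$.

It remains to treat $\gamma_0$. Since $DQ\le\Theta\le K$, every entry $y$ satisfies
$$\Big|\omega(y)-\frac y{Mv}\Big|\le\frac1{DQ}+\frac1\Theta\le\frac2{DQ},\qquad\text{and also}\qquad\frac1{Mv}\le\frac2{DQ}.$$
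The total weights of $\beta$ and $\beta'$ thus differ by at most $2(2c+1)/(DQ)\le 6c/(DQ)$. Every partial sum ending in $\gamma_0$ shifts by this same difference.

There are fewer than $CT$ light entries, so the partial sums take at most $QCT$ values modulo $1$. For each value, the shift changes the marking decision with probability at most
$$2\Big(\frac{6c}{DQ}+\frac1\Theta\Big)\le\frac{14c}{DQ}.$$
Hence some mark in $\gamma_0$ changes with probability at most $14cCT/D\le14c/M$.

Each stage therefore fails with probability at most $22c/M$. Stages $1,\dots,C$ together fail with probability at most $\varepsilon/2$.

*The distinguished piece becomes short.* Heavy weights lie in $[0,2/M)$, and top weights are at least $1/(2M)$. A run of consecutive heavy entries containing $2M$ top entries has weight at least $1$. The running sum passes an integer during this run, so the run contains a mark.

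In a new piece only the last entry can be marked, and the light entries split it into at most $CT$ heavy runs. It therefore contains at most $2MCT<T_{j+1}$ top entries.

Let $N_j$ count the classes occurring at least $T_j$ times in the distinguished piece of $g$ after stage $j-1$. Then $N_1\le C$. If stage $j$ finds no heavy class, then $N_{j+1}=0$. Otherwise the top class is counted in $N_j$ but not in $N_{j+1}$, and no class becomes newly counted. Hence $N_{C+1}=0$, and both distinguished pieces have at most $W$ entries.

Finally, $|\mathcal S|=p_0^3(M\Theta)^C$ is small, and every step uses polynomial-time rational arithmetic. ∎

## 4. Stable approximate positions

### Items

Pad a word $z$ on the left with a new letter. A position $i\in[1,|z|]$ is an *item* if its window $z_{i-2K}\cdots z_i$ has no period $d\in[1,K]$. Position $1$ is always an item. We use three facts.

**(a)** *A word is determined by its length, its items, and their letters.* At a non-item $i$ we have $z_i=z_{i-d}$ for some period $d\le K$ of the preceding $2K$ letters. Any other such period $d'$ predicts the same letter, because $z_{i-d}=z_{i-d-d'}=z_{i-d'}$.

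**(b)** *A run of non-items contains at most $K$ distinct letters.* Each of its letters copies one of the preceding $K$.

**(c)** *Distinct items at distance $d\le K$ have distinct windows.* Otherwise these windows would have period $d$.

### Anchors

We use the following result of Cole and Vishkin [3]. On a union of directed paths properly colored with $N_0$ colors, a deterministic local rule selects a maximal independent set. The decision at a vertex depends only on the colors within $O(\log^*N_0)$ steps.

Let $A_0$ be the set of items. For $e=0,\dots,\log K-1$, join points of $A_e$ at distance less than $2^{e+1}$. Inductively, points of $A_e$ are at least $2^e$ apart, so this graph is a union of paths. It is properly colored by the windows, by (c). Let $A_{e+1}$ be the selected maximal independent set.

The points of $A_{\log K}$ are the *anchors*. They are at least $K$ apart. Summing geometric series gives two further properties:

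- every item is within $2K$ of an anchor;
- whether a position is an anchor depends only on the word within distance $\rho K$ of it, where $3\le\rho=O(\log^*n)$.

We add two sentinel anchors, at $-K$ and $|z|+K$.

### Segments

For $s\in\mathcal S$, apply Lemma 4 to the sequence of gaps between consecutive anchors. The pieces give boundaries
$$-K=y_0<y_1<\dots<y_N=|z|+K,\qquad N<n.$$
*Segment $i$* is the interval $[y_i,y_{i+1})$.

Consider an edit $z=PwS\to z'=Pw'S$ at position $t$. Call the positions in $(t,t+|w|+2K]$ of $z$, and those in $(t,t+|w'|+2K]$ of $z'$, *affected*. The unaffected positions of the two words correspond naturally, and corresponding positions have equal windows.

The anchors also correspond, except within distance $\rho K+b+1$ of $t$. Since $O(\rho+b)\le c$ for large $n$, the two gap sequences are neighbors. We take $\beta$ and $\beta'$ to span this entire neighborhood of $t$, truncated at the sentinels.

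Put $W'=(W+1)(4K+1)$. By Lemma 4, all but an $\varepsilon$ fraction of the seeds satisfy the following condition.

**(G1)** The segments of $z$ and $z'$ correspond index by index. One *edited segment* contains $t$ and every position of the word in $(t,t+b+2K+1]$. It has at most $W'$ items in each word. Every other segment keeps its length, the offsets of its items, and their letters.

### Labels

Put $L=\lceil\sqrt{\log n}\rceil$, $B=2^L$ and $\ell=c(L+W')$. For $o\in\{0,\dots,\ell-1\}$, define
$$\operatorname{rd}(y)=\ell\lfloor(y+o)/\ell\rfloor.$$
Then $|\operatorname{rd}(y)-y|<\ell$. For each integer $y$, exactly one $o$ gives $\operatorname{rd}(y)\ne\operatorname{rd}(y+1)$.

An index interval is *aligned* if it has the form $[jB^e,(j+1)B^e)$ with $0\le e<L$. The base-$B$ expansion of $i<n$ partitions $[0,i)$ into fewer than $BL$ aligned intervals. Summing over these intervals $[i_1,i_2)$, define the label of segment $i$ by
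$$\lambda_i=y_0+\sum\operatorname{rd}(y_{i_2}-y_{i_1}).$$
An item $y$ in segment $i$ receives the label $\lambda_i+\operatorname{rd}(y-y_i)$.

Each label is within $(BL+1)\ell$ of the position it represents. Let $E$ be the least power of two with $E\ge(BL+1)\ell+b+2K+1$. Then $\log E=O(\sqrt{\log n})$.

Under (G1), at most $L+W'$ relevant arguments of $\operatorname{rd}$ change, each by one. They come from the aligned intervals containing the edited segment, and from the offsets of unaffected items in that segment. Thus all but an $\varepsilon$ fraction of the values $o$ satisfy the next condition.

**(G2)** All segments and all unaffected items keep their labels.

## 5. Encoding words as vectors

### Types and cells

An item has *level* $0$ and is its own *owner*. The positions in a maximal run of non-items of length in $[2^{\nu-1},2^\nu)$ have level $\nu$. Their owner is the item just before the run. The *type* of a position is the pair $(\nu,\sigma)$ of its level and its letter.

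For an edit, let $m(\nu,\sigma)$ be the change in the number of positions of type $(\nu,\sigma)$. The vector $m$ does not depend on $s$ or $o$.

Call a position of $z$ *involved* if it is an affected item, or if it belongs to a maximal run of non-items meeting $[t,t+|w|+2K+1]$. Define involved positions of $z'$ in the same way, using $w'$. We record four consequences.

- Uninvolved positions correspond, with equal types and corresponding unaffected owners.
- By (b), the involved positions of both words have at most $Y=2(b+2K+2)(K+1)$ types in total.
- The owner of an involved position of level $\nu$ has its label within $2^\nu+E\le2^{\nu+1}E$ of $t$.
- Under (G1), every involved run lies in the edited segment, because it meets that segment and contains no anchor.

Put $J=cY$ and $\Lambda=8EJ$. For $u\in\{0,\dots,J-1\}$, define
$$\operatorname{cell}_{\nu,u}(y)=\Big\lfloor\frac{\lfloor y/2^\nu\rfloor+8Eu}{\Lambda}\Big\rfloor.$$
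For fixed $\nu$, these functions jump only at multiples of $2^{\nu+3}E$. At each such multiple, exactly one $u$ gives a jump. Therefore all but a fraction $Y/J=\varepsilon$ of the values $u$ satisfy the last condition.

**(G3)** For every level $\nu$ of an involved position, $\operatorname{cell}_{\nu,u}$ is constant on $[t-2^{\nu+1}E,\ t+2^{\nu+1}E]$.

A *system* is a triple $l=(s,o,u)$. The number of systems is
$$\mu=|\mathcal S|\,\ell J\le(\log n)^{1/2+o(1)}.$$
A system is *good* for an edit if (G1), (G2) and (G3) hold. We have shown that, for every edit of every word, at least $(1-3\varepsilon)\mu$ systems are good.

### The vector of a word

Let $p$ be the least prime greater than $2k(b+2K)$, and put $R=2\Lambda$. For each system $l$ we define a vector $X_l(z)$ over $\mathbb F_p$. Its coordinates are called *tokens* and are of two kinds.

*Mass tokens.* Each position of type $(\nu,\sigma)$ whose owner has label $\lambda$ adds $1$ to the token $(\nu,\sigma,\operatorname{cell}_{\nu,u}(\lambda))$.

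*Segment tokens.* Segment $i$ adds $1$ to the token
$$\big(\Delta,\ \lfloor\lambda_i/\Delta\rfloor,\ i\bmod R,\ \mathrm{desc}\big),\qquad \Delta=\max\{E,\ 2^{\lfloor\log(y_{i+1}-y_i)\rfloor-2}\}.$$
If the segment has more than $W'$ items, $\mathrm{desc}$ is blank. Otherwise it records the segment's length modulo $R$ and, in order, the letter and the offset modulo $R$ of each item. Only the second entry of this token depends on $o$, and no entry depends on $u$.

Write $\mathbf e$ for unit vectors. In a good system, an edit at position $t$ changes $X_l$ by
$$\sum_{\nu,\sigma}m(\nu,\sigma)\,\mathbf e_{(\nu,\sigma,\operatorname{cell}_{\nu,u}(t))}+\mathbf e_{\rm new}-\mathbf e_{\rm old},\tag{2}$$
where "old" and "new" are the tokens of the edited segment. Indeed, the uninvolved positions and the other segments cancel by (G1) and (G2). The involved positions fall in the cell of $t$ by (G3).

The vector $m$ is nonzero modulo $p$, because the number of occurrences of some letter changes by a nonzero amount of absolute value at most $b$.

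**Lemma 5.** Suppose distinct $z,z'\in\Sigma^n$ are joined by at most $2k$ edits, and $l$ is good for all of them. Then $X_l(z)\ne X_l(z')$.

*Proof.* Suppose the vectors are equal. Both words have the same number of segments and the same labels $\lambda_i$.

We first show that segments with indices $i<i'$ never have the same token, whether they come from the same word or from different words. Otherwise $|\lambda_i-\lambda_{i'}|<\Delta$. In the word that supplies segment $i$, this gives
$$y_{i'}-y_i<\Delta+2E\le3\Delta.$$
If $\Delta>E$, segment $i$ has length at least $4\Delta$, a contradiction. If $\Delta=E$, then $0<i'-i<3E<R$, contradicting $i\equiv i'\pmod R$.

Hence segment $i$ has the same token in both words, for every $i$. A segment that was never edited is unchanged. Every other segment has a nonblank description in both words, by (G1) applied to its first and last edits. It follows that the words have equally many items, and that their $j$-th items have equal letters and positions congruent modulo $R$.

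Each edit changes a level-$0$ mass count by at most $b+2K$. By the choice of $p$, these counts are therefore equal as integers. So some bijection between the items of $z$ and $z'$ preserves cells, and moves each position by less than $\Lambda+2E<R$. The order-preserving bijection minimizes the largest displacement, so it satisfies the same bound.

Thus the $j$-th items have equal positions for every $j$. By (a), $z=z'$. ∎

## 6. Hashing the vectors

### Templates

Suppose distinct $z,z'\in\Sigma^n$ are joined by $r\le2k$ edits, with positions $t_j$ and vectors $m_j$. Let $G$ be the set of systems that are good for all these edits. Then $|G|\ge(1-6k\varepsilon)\mu$.

Let $\nu_*$ be the least level at which some $m_j$ is nonzero modulo $p$, and put $\tau_j=\lfloor t_j/2^{\nu_*}\rfloor$. For $\nu\ge\nu_*$, we have $\operatorname{cell}_{\nu,u}(t_j)=\operatorname{cell}_{\nu,u}(2^{\nu_*}\tau_j)$.

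Consider the old or new token of the segment edited at step $j$, in a system of $G$. The segment has length less than $8\Delta$ and contains $t_j$, so $|\lambda_i-t_j|<9\Delta$.

We also have $2^{\nu_*}\le16\Delta$. Indeed, $m_j$ is nonzero at some level $\nu\ge\nu_*$. If $\nu=0$, the claim is trivial. Otherwise the old or new segment contains a run of length at least $2^{\nu-1}$, and their lengths differ by at most one, so $2^{\nu-1}\le 8\Delta$. Consequently
$$\big|\lfloor\lambda_i/\Delta\rfloor-\lfloor2^{\nu_*}\tau_j/\Delta\rfloor\big|\le26.\tag{3}$$

By (2), the differences $v_l=X_l(z')-X_l(z)$ for $l\in G$ are determined by the following data:

1. the number $r$, the set $G$, and the nonzero vectors $m_j$ modulo $p$, each with at most $Y$ nonzero entries;
2. for each $j$ and each seed $s$ occurring in $G$, the first, third and fourth entries of the old and new segment tokens;
3. for each $j$ and each $l\in G$, the two signed differences in (3);
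4. the integers $\tau_1,\dots,\tau_r\in[0,2n]$.

Any data in these ranges define vectors $v_l$ through (2), whether or not they come from actual words. Call the data a *template* if $|G|\ge(1-6k\varepsilon)\mu$ and $v_l\ne0$ for all $l\in G$. By Lemma 5, every pair $z,z'$ as above yields a template.

Let $\Gamma$ bound the number of choices for data 1–3. We may take
$$\log\Gamma=O\big(\mu+Y\log(p|\Sigma|\log n)+|\mathcal S|W'\log(R|\Sigma|)\big)\le(\log n)^{1/2+o(1)}.$$
Thus $\Gamma$, $\Lambda$, $4^\mu$ and $p^\mu$ are all $n^{o(\varepsilon)}$. In particular, the templates can be listed in polynomial time.

### Groups of templates

A template is *crowded* if $|\tau_j-\tau_{j'}|<\Lambda$ for some $j\ne j'$. The crowded templates form one group.

For any other template, let $\tau$ be the largest $\tau_j$ such that $m_j$ is nonzero at level $\nu_*$. Put this template in the group indexed by $(\nu_*,\lfloor\tau/\Lambda\rfloor)$.

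Within any group, one of the $\tau_j$ has only $O(\Lambda)$ choices once the others are fixed. Therefore
$$\text{each group contains at most }n^{r-1+o(\varepsilon)}\text{ templates with }r\text{ edits.}\tag{4}$$

Order the tokens that occur in templates. Segment tokens come first. Mass tokens follow by decreasing level, and within a level by increasing cell. Break ties lexicographically. A token *closes* a template if it is the last token in the support of one of its vectors $v_l$. Each template has at most $\mu$ closing tokens.

Consider a template in the group $(\nu_*,\kappa)$. In each system, its $r$ edits lie in distinct cells at level $\nu_*$, so their contributions at that level cannot cancel. No lower level occurs. Since $0\le8Eu<\Lambda$, every closing token has level $\nu_*$ and cell $\kappa$ or $\kappa+1$. Counting the crowded group as well, we obtain:
$$\text{each token closes templates from at most three groups.}\tag{5}$$

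### Choosing the hash

Put $A=(2k-1)/(k+1)$ and
$$d=\Big\lceil\frac{(A+14k\varepsilon)\log n}{\mu\log p}\Big\rceil.$$
For each $i\in\{0,\dots,k\}$ and each system $l$, we choose a linear map $\Phi_{i,l}$ into $\mathbb F_p^d$ by specifying its value on each token. Tokens occurring in no template receive the value zero. Define
$$H_i(z)=\big(\Phi_{i,l}(X_l(z))\big)_l.$$
This takes $\lceil\mu d\log p\rceil=(A+O(\varepsilon))\log n$ bits, as required.

A *test* consists of a template with $r$ edits and a set $I\subseteq\{0,\dots,k\}$ of size $a+1$, where $a=\lceil r/2\rceil$. It inherits the group and the closing tokens of its template. The test *fails* if $\Phi_{i,l}(v_l)=0$ for all $i\in I$ and $l\in G$. Theorem 3 follows if we find maps for which no test fails.

For independent uniform token values, a test fails with probability
$$p^{-d(a+1)|G|}\le n^{-(a+1)(1-6k\varepsilon)(A+14k\varepsilon)}\le n^{-(a+1)A-\varepsilon}\le n^{-(r-1)-\varepsilon}.\tag{6}$$
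The second inequality uses $A<2$ and holds for large $n$. The last uses $r\le 2a$ and
$$(a+1)(2k-1)-(2a-1)(k+1)=3(k-a)\ge0.$$

We now assign values to the tokens in order, fixing all pairs $(i,l)$ at once for each token. For a test $e$, let $P(e)$ be its conditional failure probability when the unassigned values are uniform. Let $f(e)$ be the number of its closing tokens that are still unassigned. Give each group the potential
$$\Psi=\sum_{e\text{ in the group}}4^{f(e)}P(e).$$
By (4) and (6), every group initially has $\Psi\le4^\mu n^{-\varepsilon+o(\varepsilon)}<1$.

The probability $P(e)$ is a product over the pairs $(i,l)\in I\times G$. Each factor equals $p^{-d}$ until the last token in the support of $v_l$ is assigned, and is fixed at $0$ or $1$ afterwards. Assigning a token therefore changes only the terms of the tests it closes.

If the token's values are chosen uniformly, the expected sum of these terms within a group is one quarter of its previous value. By Markov's inequality, that group's potential increases with probability at most $1/4$. By (5), at most three groups are concerned. Hence some choice increases no potential.

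We find such a choice by trying all $p^{d\mu(k+1)}=n^{2k-1+O(\varepsilon)}$ possibilities and evaluating the potentials exactly. There are polynomially many tokens and tests, so the whole procedure takes polynomial time.

At the end, every $f(e)$ is zero, every $P(e)$ is $0$ or $1$, and every potential is less than $1$. Hence no test fails. This proves Theorem 3, and with it Theorems 1 and 2. ∎

## 7. What remains open

Together with the lower bound of [6], Theorem 1 places the optimal alphabet exponent between $k$ and $2k-1$, with or without the requirement of polynomial time. For two deletions, the range for efficient codes shrinks from $[2,7]$ to $[2,3]$. We do not determine the exact exponent.
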